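\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Scalar-mean rigidity and homogeneous spaces]{Scalar-mean rigidity for products of convex bodies and homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

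\begin{abstract}
We prove scalar-mean rigidity for the product of a smooth convex body, a flat torus and a normal homogeneous space of positive Ricci curvature. The theorem holds in all dimensions and for Lipschitz maps, with no hypothesis on spin structures or on the Euler characteristic. Its closed case is the length version of Gromov's extremality conjecture for compact symmetric spaces, including compact Lie groups. The proof stretches the metric along one-forms built from Killing fields, with a sharp bound on the loss of weighted scalar curvature. We also obtain a Listing-type theorem when the homogeneous factor is Einstein.
\end{abstract}
\maketitle

\section{Introduction}

A basic problem in scalar curvature geometry is to find the metrics that cannot be enlarged without lowering the scalar curvature or the mean curvature of the boundary. For spin maps, the Dirac operator gives many examples. They include round spheres \cite{Llarull}, and manifolds with nonnegative curvature operator, convex boundary and nonzero Euler characteristic \cite{GS,Lott}. Gromov asked whether the spin condition is needed in such results \cite{GromovFour}. For the Euclidean ball it is not.

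\begin{theorem}[\cite{WWZ} for $n\le4$, \cite{WWXZ} for all $n$]\label{thm:old}
Let $(M^n,g)$ be compact and connected, with $\Sc_g\ge0$ and $H_{\partial M}\ge n-1$. If $\partial M$ has a distance non-increasing smooth map of nonzero degree to $\sph^{n-1}$, then $M$ is the Euclidean unit ball and the map is an isometry.
\end{theorem}

Wang--Wang--Zhu \cite{WWZ} introduced a dimension reduction by capillary hypersurfaces, which preserves a comparison between the mean curvature and the trace norm $\|\cdot\|_\tr$, that is, the sum of the singular values. They also treated Lipschitz maps. Wang--Wang--Xie--Zhu \cite{WWXZ} carried the reduction through the singularities, and obtained in addition the rigidity of strictly convex Euclidean domains and of round spheres. Hyperbolic balls were then treated by Jiang--Wang \cite{JW} and Lu \cite{Lu}. Lu also proved the rigidity of products of balls and tori in total dimension at most seven; such products were considered by Gromov in \cite{GromovBoundary}.

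All of these non-spin models have constant sectional curvature. In this paper we allow a curved factor from a much larger class. Recall that a \emph{normal homogeneous space} is a quotient $G/H$ of a compact connected Lie group with a bi-invariant metric, metrized so that $G\to G/H$ is a Riemannian submersion. Examples are the symmetric spaces of compact type, the groups $G$ themselves, and flag and Stiefel manifolds with their normal metrics.

We work in the following setting, in which all manifolds are oriented.
\begin{itemize}
\item $(X^k,g_X)$ is a normal homogeneous space with $\Ric_X>0$, or a point.
\item $l,m\ge0$ are integers with $n=k+l+m\ge2$, and $(M^n,g)$ is a smooth compact connected Riemannian manifold whose boundary is empty exactly when $m=0$.
\item $F\colon M\to X$ and $\eta\colon\partial M\to\sph^{m-1}$ are Lipschitz, and $\tau\colon M\to\T^l$ is continuous.
\end{itemize}
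Extend $\eta$ continuously to $\bar\eta\colon M\to\D^m$, and let $\deg(F,\tau,\eta)$ be the degree of
\[
(F,\tau,\bar\eta)\colon(M,\partial M)\to(X\times\T^l\times\D^m,\ X\times\T^l\times\sph^{m-1}).
\]
For $m\ge2$ this is the degree of the restriction to $\partial M$. Relations involving derivatives of Lipschitz maps are understood almost everywhere.

\begin{theorem}\label{thm:main}
Suppose that $\deg(F,\tau,\eta)\ne0$ and that $F$ is distance non-increasing. If
\[
\Sc_g\ge\Sc_X\ \text{ on }M,\qquad H_{\partial M}\ge\|d\eta\|_\tr\ \text{ on }\partial M,
\]
then
\begin{enumerate}
\item $(M,g)$ is a Riemannian product $Y\times K$, where $Y$ is closed and $K\subset\R^m$ is a compact convex domain with smooth boundary;
\item $\eta$ is the Gauss map of $K$, and $F$ factors through $Y$;
\item $(F,\tau')\colon Y\to X\times\T^l$ is a Riemannian covering, for some flat metric on $\T^l$ and some $\tau'$ homotopic to $\tau|_Y$.
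\end{enumerate}
\end{theorem}

Conversely, every such product satisfies both inequalities with equality. When $X$ is a point and $l=0$, the impossibility of strict inequalities is contained in \cite[Theorem 2.1]{WWXZ}. In that case Theorem \ref{thm:main} adds the classification of all equality cases, where $K$ need not be strictly convex; for related results see \cite{KY} in low dimensions and \cite{Chow} for spin manifolds. The main point of the theorem is the factor $X$. We record two consequences.

\begin{corollary}\label{cor:convex}
Suppose that $K_0\subset\R^m$, $m\ge2$, is a compact convex domain with smooth boundary, and that $F\colon M\to X$ and $P\colon\partial M\to\partial K_0$ are distance non-increasing. If $(F,\tau,P)\colon\partial M\to X\times\T^l\times\partial K_0$ has nonzero degree and
\[
\Sc_g\ge\Sc_X,\qquad H_{\partial M}\ge H_{\partial K_0}\circ P,
\]
then $M=Y\times K$, where $Y$ is a Riemannian cover of the product of $X$ with a flat torus and $K\subset\R^m$ is convex. If $\partial K_0$ has positive principal curvatures, then $K$ is a translate of $K_0$, and $P$ is the projection to $\partial K$ followed by the translation.
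\end{corollary}

Theorem \ref{thm:old} is the case $k=l=0$, $K_0=\D^n$. At the other extreme, $l=m=0$ gives the following statement.

\begin{corollary}\label{cor:closed}
Suppose that $X^n$ is a normal homogeneous space with $\Ric_X>0$ and that $(M^n,g)$ is closed and connected with $\Sc_g\ge\Sc_X$. Then every distance non-increasing map $M\to X$ of nonzero degree is a Riemannian covering.
\end{corollary}

Gromov conjectured that compact symmetric spaces are area extremal with respect to all maps of nonzero degree, and area rigid when their Ricci curvature is positive \cite[Section 4]{GromovDozen}. Every compact symmetric space is finitely covered by some $X\times\T^l$, so Theorem \ref{thm:main} proves this conjecture with lengths in place of areas. The Dirac operator method, under spin-type hypotheses, covers Hermitian symmetric spaces \cite{MinOo}, symmetric spaces with $\operatorname{rk}G-\operatorname{rk}H\le1$ \cite{GS}, and normal homogeneous spaces with $\operatorname{rk}G=\operatorname{rk}H$ \cite{Goette}. For semisimple Lie groups, Sun--Dai \cite{SunDai} proved rigidity among left-invariant metrics. To our knowledge, Corollary \ref{cor:closed} is new already for the identity map of $\mathrm{SU}(3)$.

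When $X$ is Einstein, the two interior hypotheses can be merged into one scale-invariant inequality, as Listing \cite{Listing} did for even-dimensional spheres.

\begin{theorem}[Listing-type rigidity]\label{thm:listing}
Suppose that $X$ is Einstein and $\deg(F,\tau,\eta)\ne0$. If
\[
\Sc_g\ge\tr_gF^*\Ric_X\ \text{ on }M,\qquad H_{\partial M}\ge\|d\eta\|_\tr\ \text{ on }\partial M,
\]
then conclusions (1) and (2) of Theorem \ref{thm:main} hold, and $(F,\tau')\colon Y\to X\times\T^l$ is a totally geodesic covering map for some $\tau'$ homotopic to $\tau|_Y$.
\end{theorem}

This applies to every symmetric space of compact type, since replacing $g_X$ by the Einstein metric $\Ric_X$ changes neither the hypothesis nor the conclusion.

\begin{remark}
The one deep external input is Gromov's width inequality for overtorical bands, recalled in Appendix \ref{app:band}. We use it in arbitrarily high dimensions, even when $n$ is small, but we do not use its sharp constant. We prove nothing about maps that are only area non-increasing.
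\end{remark}

\subsection*{Proof outlines}
If the inequalities are strict, we enlarge $g$ and deform the maps until they have a very small Lipschitz constant, while keeping a positive lower bound for a weighted scalar curvature. This contradicts the band inequality.

Each enlargement replaces $g$ by $g+\alpha\otimes\alpha$, where $\alpha$ solves an equation of prescribed mean curvature. For exact $\alpha$ this is the graph construction behind the Jang equation \cite{SY81}. The idea of shortening a map by successive graphs, the telescoping of the inverse metrics, and the final appeal to a torical obstruction appear in OpenAI's work \cite{OAI}; see also Bi's proof of the weighted cube inequality \cite{Bi}. We add three ingredients.
\begin{enumerate}
\item A convex weight near $\partial M$ turns the boundary inequality into an interior one. Then $m$ smooth graphs replace the capillary hypersurfaces of \cite{WWZ,WWXZ}.
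\item For the factor $X$ we use forms $\alpha$ that are \emph{not closed}. They come from Killing fields, and $F$ is moved along the same fields. Finitely many such moves make $F$ as short as we wish, and the loss of weighted scalar curvature is at most $\tr_gF^*\Ric_X$ plus an arbitrarily small error. This is the main step. It is modelled on the system in which $\partial_tg=F^*g_X$ and $F$ follows the harmonic map heat flow (compare \cite{Muller}), but we never solve that system.
\item For rigidity we vary a Robin eigenvalue problem and apply Reilly's formula, as in \cite{WWXZ}. An extra parameter in the comparison gives $\int_{\partial M}\eta=0$. We can then use $\eta$ as Neumann data, which requires no strict convexity and no smoothness of $\eta$.
\end{enumerate}

\subsection*{Organization of the article}
Section \ref{sec:prep} collects the facts on graphs and Killing fields. Section \ref{sec:stretch} contains the two stretching constructions. Section \ref{sec:extremal} proves extremality, and Section \ref{sec:proof} proves rigidity. The curvature computation and the maximum principles for graphs are in Appendices \ref{app:graph} and \ref{app:mp}. The band inequality is stated in Appendix \ref{app:band}.

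\section{Preparations on weighted graphs and Killing fields}\label{sec:prep}

Let $\nu$ be the outer unit normal of $\partial M$, let $A=\nabla\nu$, and let $H_{\partial M}=\tr A$. For a smooth positive measure $\mu=e^{-\phi}dv_g$, the weighted scalar curvature \cite{Perelman} and the weighted mean curvature are
\[
\Sc_{g,\mu}=\Sc_g+2\Delta\phi-|\nabla\phi|^2,\qquad H_{g,\mu}=H_{\partial M}-\partial_\nu\phi .
\]
We write $\Div_\mu Z=\Div Z-Z(\phi)$ and $\Delta_\mu=\Div_\mu\nabla$. Then
\begin{equation}\label{eq:weight}
\Sc_{g,e^{-v}\mu}=\Sc_{g,\mu}+2\Delta_\mu v-|\nabla v|^2 .
\end{equation}
We shall often change $g$ and keep $\mu$ fixed, so that $\phi$ changes. Products of one-forms are symmetric products, so $\alpha^2=\alpha\otimes\alpha$. For a two-form we use the norm $|\sigma|^2=\sum_{i,j}\sigma(e_i,e_j)^2$, and $\|\cdot\|$ is the operator norm of a linear map.

To a one-form $\alpha$ we associate
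\begin{equation}\label{eq:WZ}
W=\sqrt{1+|\alpha|_g^2},\qquad Z=\frac{\alpha^\sharp}{W},\qquad \cH=\Div_\mu Z .
\end{equation}
Note that $(g+\alpha^2)^{-1}=g^{-1}-Z\otimes Z$. The next three lemmas are proved in Appendices \ref{app:graph} and \ref{app:mp}. In them, the manifold is closed.

\begin{lemma}\label{lem:graph}
For every smooth one-form $\alpha$,
\[
\Sc_{g+\alpha^2,\mu}\ge\Sc_{g,\mu}+\cH^2+2Z(\cH)-\tfrac14|d\alpha|_g^2 .
\]
\end{lemma}

\begin{lemma}\label{lem:exist}
Suppose that $I\ni0$ is an open interval and $\chi\colon I\to\R$ is an increasing diffeomorphism with $\chi(0)=0$. For every smooth one-form $B$ and smooth function $h$, there is a smooth function $f$ with values in $I$ such that $\alpha=B+df$ satisfies $\cH=\chi(f)-h$.
\end{lemma}

\begin{lemma}\label{lem:barrier}
For every $\rho>0$ there is $C=C(g,\mu,\rho)$ with the following property. Suppose that $\alpha=df$ satisfies $\cH=\kappa f-h$ for a constant $\kappa>0$. If $\pm h\ge R$ on the ball $B_\rho(p)$, then $\pm\kappa f(p)\ge R-C$.
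\end{lemma}

The homogeneity of $X$ enters through the following lemma. The inequality \eqref{eq:DK} is the one used by DeTurck--Koiso \cite{DK} for the uniqueness of metrics with prescribed Ricci curvature.

\begin{lemma}\label{lem:killing}
Suppose that $X$ is normal homogeneous and $\Ric_X=g_X$. There are Killing fields $V_1,\dots,V_r$, with dual one-forms $\omega_a$, such that $\sum_a\omega_a^2=g_X$. In particular $|V_a|\le1$. For any smooth map $F$ from a Riemannian manifold to $X$ and any orthonormal frame $\{e_i\}$ of the source,
\begin{equation}\label{eq:DK}
\tfrac14\sum_a|F^*d\omega_a|^2=\sum_{i,j}\big\langle R_X(F_*e_i,F_*e_j)F_*e_j,F_*e_i\big\rangle\le|F^*g_X|^2 .
\end{equation}
\end{lemma}

\begin{proof}
An orthonormal frame of right-invariant fields on $G$ projects to Killing fields $V_a$ on $G/H$. Pairing with horizontal lifts gives $\sum_a\langle V_a,w\rangle^2=|w|^2$. Let $w$ be parallel along a geodesic with velocity $v$, and differentiate this identity twice. Since the $V_a$ are Jacobi fields,
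\[
\sum_a\langle\nabla_vV_a,w\rangle^2=\sum_a\langle V_a,w\rangle\langle R_X(V_a,v)v,w\rangle=\langle R_X(w,v)v,w\rangle .
\]
As $d\omega_a(v,w)=2\langle\nabla_vV_a,w\rangle$, this gives the equality in \eqref{eq:DK}. It also shows that the sectional curvature is nonnegative. Let $v_i$ be an orthonormal eigenbasis of $dF\,dF^*$, with eigenvalues $p_i$. The middle term of \eqref{eq:DK} is
\[
\sum_{i\ne j}\sec(v_i,v_j)p_ip_j\le\sum_{i\ne j}\sec(v_i,v_j)\frac{p_i^2+p_j^2}2=\sum_ip_i^2 . \qedhere
\]
\end{proof}

\section{Stretching the metric}\label{sec:stretch}

In this section all maps are smooth, and $M$ may be disconnected and of any dimension.

\subsection{Stretching from the boundary}
We write $|z|_\infty=\max_a|z_a|$ for $z\in\R^m$.

\begin{proposition}\label{prop:boundary}
Suppose that $(M,g,\mu)$ is compact with nonempty boundary, and that $\eta\colon\partial M\to\sph^{m-1}$ and a constant vector $\xi\in\R^m$ satisfy
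\[
H_{g,\mu}+\langle\xi,\eta\rangle>\|d\eta\|_\tr .
\]
For any $\delta,L>0$ there are a smooth positive measure $\mu'$ and a smooth map $f\colon M\to\R^m$ such that, with $g'=g+\sum_adf_a^2$,
\begin{enumerate}
\item $|f|_\infty>L$ on $\partial M$, and $f|_{\partial M}$ is homotopic to $\eta$ in $\R^m\setminus\{0\}$;
\item $\Sc_{g',\mu'}\ge\Sc_{g,\mu}+|\xi|^2-\delta$ on $\{|f|_\infty\le L\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: the weight.}
Let $s=-\operatorname{dist}(\cdot,\partial M)$, and extend $\eta$ to a collar so that it is constant along normal geodesics. On $\partial M$ we have $\Delta_\mu s=H_{g,\mu}$. Hence there are $c,s_0>0$ such that
\[
\Delta_\mu s+\langle\xi,\eta\rangle-\|d\eta\|_\tr\ge c\quad\text{on the collar }\{s\ge-2s_0\}.
\]
Let $y\colon M\to\R^m$ be the product of $\eta$ with a nonnegative cutoff function that is supported in $\{s>-s_0\}$ and equals $3\sqrt m$ on $\partial M$. Then $|y|_\infty\ge3$ on $\partial M$. Put
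\[
\ell=1+\max_a\sup_M|dy_a|_g,\qquad R_0=2\pi\ell,\qquad C_0=m\big(\tfrac12R_0^2+2(|\xi|+1)^2\big).
\]
Choose a smooth convex function $v(s)$ that vanishes near $s=-2s_0$ and has $v'=C_0/c$ on $[-s_0,0]$, and extend it by zero to $M$. Set
\[
\mu'=e^{-v}\mu,\qquad \zeta=\xi+v'\eta\colon M\to\R^m .
\]
We have $|\zeta|^2=|\xi|^2+2v'\langle\xi,\eta\rangle+(v')^2$ and $\|d\zeta\|_\tr\le v''+v'\|d\eta\|_\tr$. With \eqref{eq:weight}, this gives
\begin{equation}\label{eq:potential}
\Sc_{g,\mu'}+|\zeta|^2-2\|d\zeta\|_\tr\ge\Sc_{g,\mu}+|\xi|^2+2cv'\quad\text{on }M .
\end{equation}
Extend $g,\mu',\zeta,y$ smoothly to the double $\widehat M$ of $M$. No curvature condition is required outside $M$.

\textbf{Step 2: the graphs.}
Choose $\eps\in(0,1]$ with $2\eps\sqrt m\le c$ and $2\eps\sqrt m\,|\xi|\le\delta$, and put $\kappa=\eps/L$. We use shielding functions of the kind familiar from $\mu$-bubbles \cite{GromovFour}. For every $R$ there is a smooth odd function $\psi\colon\R\to\R$ with
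\begin{equation}\label{eq:shield}
0\le2\ell\psi'\le\tfrac12(R_0^2+\psi^2),\qquad\psi\ge R\ \text{ on }[1,\infty).
\end{equation}
Indeed, take $\psi=R_0\tan(\pi\vartheta/2)$, where $\vartheta$ is odd, $0\le\vartheta'\le1$, $\sup\vartheta<1$, and $\vartheta(1)$ is close to $1$.

Let $g_0=g$. For $a=1,\dots,m$ in turn, choose such a function $\psi_a$ and put $b_a=\psi_a(y_a)$. By Lemma \ref{lem:exist} we can solve
\[
\Div_{\mu'}Z_a=\kappa f_a-\zeta_a-b_a\quad\text{on }\widehat M,
\]
where $Z_a$ is associated with $df_a$ and $g_{a-1}$ by \eqref{eq:WZ}. Set $g_a=g_{a-1}+df_a^2$. The constant in Lemma \ref{lem:barrier} does not depend on $\psi_a$. So by taking $R$ large, after $g_{a-1}$ has been fixed, we arrange that
\[
\pm\kappa f_a>1\quad\text{on }\{\pm y_a\ge2\}.
\]
At each point of $\partial M$ there is then an index $a$ with $|f_a|>L$ and $f_a\eta_a>0$. The linear homotopy from $f$ to $\eta$ avoids $0$, which proves (1).

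\textbf{Step 3: the curvature.}
We have $\sum_aZ_a\otimes Z_a=g^{-1}-g_m^{-1}\le g^{-1}$. Thus the linear map $\R^m\to TM$ with columns $Z_a$ has $g$-operator norm at most one. Consequently
\[
\sum_aZ_a(\zeta_a)\le\|d\zeta\|_\tr,\qquad 2Z_a(b_a)\le\tfrac12(R_0^2+b_a^2)\quad\text{on }M.
\]
Since $Z_a(f_a)\ge0$, Lemma \ref{lem:graph} gives
\[
\Sc_{g_m,\mu'}\ge\Sc_{g,\mu'}-2\|d\zeta\|_\tr+\sum_a(\zeta_a-\kappa f_a)^2+\sum_a\Big[b_a^2+2b_a(\zeta_a-\kappa f_a)-2Z_a(b_a)\Big].
\]
Consider a point of $M$ where $|f|_\infty\le L$, so that $|\kappa f_a|\le\eps$. The first sum is at least
\[
|\zeta|^2-2\eps\sqrt m\,(|\xi|+v')\ge|\zeta|^2-\delta-cv' .
\]
The second sum vanishes outside $\{s>-s_0\}$. On that set $b_a\eta_a\ge0$, so the sum is at least
\[
\sum_a\Big[\tfrac12b_a^2-2|b_a|(|\xi|+1)-\tfrac12R_0^2\Big]\ge-C_0=-cv' .
\]
Now (2) follows from \eqref{eq:potential}.
\end{proof}

\subsection{Stretching along Killing fields}

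\begin{proposition}\label{prop:interior}
Suppose that $X$ is normal homogeneous with $\Ric_X=g_X$, that $(M,g,\mu)$ is closed, and that $F\colon M\to X$ is smooth. For every $\delta>0$ there are a smooth metric $g'\ge g$ and a smooth map $F'$ homotopic to $F$ such that, at every point of $M$,
\[
\|dF'\|_{g'}\le\delta,\qquad\Sc_{g',\mu}\ge\Sc_{g,\mu}-\tr_gF^*g_X-\delta .
\]
\end{proposition}

We first set up the iteration. A \emph{state} is a triple $(g,F,\theta)$, consisting of a metric on $M$, a map $M\to X$ and a positive number, such that
\[
T:=\theta F^*g_X\le\tfrac23g .
\]
Our aim is to make $\theta$ large. Given a constant $\Lambda>1$, we attach to a state the quantities
\begin{gather*}
\lambda=\Lambda/\theta,\qquad\bar g=g-T,\qquad\Psi=\log\frac{\det g}{\det\bar g}\ge0,\qquad D=\Sc_{g,\mu}-\lambda\Psi,\\
\beta_a=\sqrt\theta\,F^*\omega_a,\qquad q_a=\lambda\big(|\beta_a|_{\bar g}^2-|\beta_a|_g^2\big)-\tfrac14|d\beta_a|_g^2 .
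\end{gather*}
By Lemma \ref{lem:killing}, $\sum_a\beta_a^2=T$. Hence $|\beta_a|_g^2\le1$ and $|\beta_a|^2_{\bar g}\le3$. Moreover $\tr_{\bar g}T-\tr_gT\ge|T|_g^2$, so \eqref{eq:DK} gives
\begin{equation}\label{eq:sumq}
\sum_aq_a\ge\frac{\Lambda-1}\theta\,|T|_g^2 .
\end{equation}

For the given $g$ and $F$, we have $\Psi/\theta\to\tr_gF^*g_X$ uniformly as $\theta\to0$. Fix $\Lambda>1$ and $\theta_0>0$ such that $(g,F,\theta_0)$ is a state with
\begin{equation}\label{eq:initial}
D\ge\Sc_{g,\mu}-\tr_gF^*g_X-\delta/2 ,
\end{equation}
and fix $\theta_1>\max\{\theta_0,\delta^{-2}\}$. From now on we consider arbitrary states with $\theta\in[\theta_0,2\theta_1]$, and a small step size $\eps\le\frac14$. \emph{The constants $C$, and the required smallness of $\eps$, depend only on $\dim M$, $X$, the fields $V_a$, $\Lambda$, $\theta_0$ and $\theta_1$. They do not depend on the state.}

The \emph{$a$-th move} is defined as follows. Put $B=\eps\beta_a$. By Lemma \ref{lem:exist} there is a smooth $f\colon M\to(-\frac\pi2,\frac\pi2)$ such that
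\[
\alpha=B+df\quad\text{satisfies}\quad\cH=\lambda\tan f .
\]
Let $\varphi^a_t$ be the flow of $V_a$. We keep $\theta$ and set
\[
g'=g+\alpha^2,\qquad F'(x)=\varphi^a_{\eps f(x)/\sqrt\theta}\big(F(x)\big).
\]
Then $F'$ is homotopic to $F$, and at each point $x$,
\begin{equation}\label{eq:dF}
\sqrt\theta\,dF'=d\varphi^a_{\eps f(x)/\sqrt\theta}\circ\big(\sqrt\theta\,dF+\eps V_a\otimes df\big).
\end{equation}

\begin{lemma}\label{lem:move}
The triple $(g',F',\theta)$ is a state. If primes denote its quantities and $E=|Z-B^\sharp|_g^2$, then pointwise
\begin{enumerate}
\item $g'-\frac32T'\ge g-\frac32T+\frac14(B^2+df^2)$;
\item $D'\ge D+\eps^2q_a+\lambda E-C\eps^4$;
\item $|q_b'-q_b|\le C(\eps+E)$ for $b=1,\dots,r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The flow of $V_a$ is isometric, so \eqref{eq:dF} gives
\[
T'=T+2B\,df+\eps^2|V_a|^2df^2 .
\]
The increment of $g-\frac32T$ is therefore $B^2-B\,df+(1-\frac32\eps^2|V_a|^2)df^2$. This proves (1) and shows that we obtain a state.

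In the same way, $\bar g'=\bar g+B^2+(1-\eps^2|V_a|^2)df^2\ge\bar g+B^2$. Hence
\begin{equation}\label{eq:Psi}
\Psi'-\Psi\le2\log W-\log(1+|B|_{\bar g}^2)\le2\log W-|B|_{\bar g}^2+C\eps^4 .
\end{equation}
Next, $Z(f)=\langle\alpha,\alpha-B\rangle_g/W\ge-\eps^2/4$. For $\eps^2\le2\lambda$ it follows that
\[
\cH^2+2Z(\cH)=2\lambda Z(f)+\lambda\big(\lambda+2Z(f)\big)\tan^2f\ge2\lambda Z(f).
\]
Since $d\alpha=\eps\,d\beta_a$, Lemma \ref{lem:graph} and \eqref{eq:Psi} yield
\[
D'-D\ge\lambda\big(2Z(f)-2\log W+|B|_{\bar g}^2\big)-\tfrac14\eps^2|d\beta_a|_g^2-C\eps^4 .
\]
Using $\alpha(Z)=W-W^{-1}$ and $|Z|_g^2=1-W^{-2}$, we find
\begin{gather*}
2Z(f)-2\log W=E-|B|_g^2+J(W),\\
J(W):=2(W-W^{-1})-2\log W-1+W^{-2}.
\end{gather*}
Here $J(1)=0$, and $dJ/dW=2(1-W^{-1})(1+W^{-2})\ge0$ for $W\ge1$. Thus $J(W)\ge0$, and (2) follows.

For (3), note that $d\beta_b=\sqrt\theta\,F^*d\omega_b$. So $q_b(x)$ is a smooth function of $g_x$, $\theta$ and the one-jet of $F$ at $x$, and $|q_b|\le C$ for all states. If $|Z|_g\ge\frac12$ at $x$, then $E\ge\frac1{16}$ and (3) is immediate. Otherwise
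\[
|g'-g|_g=|\alpha|_g^2\le\tfrac43|Z|_g^2\le\min\{\tfrac13,\ 3(E+\eps^2)\},\qquad|df|_g\le1 .
\]
By \eqref{eq:dF} and $|f|<\pi/2$, the one-jets of $F$ and $F'$ at $x$ differ by at most $C\eps$. In a $g$-orthonormal basis of $T_xM$, the data of both states lie in a fixed compact subset of the domain of the function $q_b$. It is Lipschitz on that set, which proves (3).
\end{proof}

A single move may decrease $D$ by an amount of order $\eps^2$. After a full cycle of moves these terms add up with the good sign, and there is room to increase $\theta$.

\begin{lemma}\label{lem:cycle}
Let $\gamma=\min\{\frac1{24},\frac{\Lambda-1}{3\Lambda}\}$. Apply the moves $1,\dots,r$ in order to a state $(g_0,F_0,\theta)$, and call the successive states $(g_a,F_a,\theta)$. Then $(g_r,F_r,(1+\gamma\eps^2)\theta)$ is a state, and its function $D$ is at least $D_0-C\eps^3$.
\end{lemma}

\begin{proof}
Write $T_a,D_a,q_b^{(a)}$ for the quantities of the $a$-th state, and $f_a,E_a$ for those of the $a$-th move. Fix a tangent vector $v$ of $M$ and set
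\[
w_a=\sqrt\theta\,dF_a(v),\qquad N=\Big(\sum_{a=1}^r\big(\eps^2\omega_a(w_{a-1})^2+df_a(v)^2\big)\Big)^{1/2}.
\]
The map $\omega=(\omega_1,\dots,\omega_r)\colon TX\to\R^r$ is isometric on each fibre. By \eqref{eq:dF}, $|w_a|\le|w_r|+r\eps N$. All flow times are at most $C\eps$, so \eqref{eq:dF} also gives $|\omega(w_a)-\omega(w_{a-1})|\le C\eps(|w_r|+N)$. Comparing $\omega_a(w_r)$ with $\omega_a(w_{a-1})$ for each $a$, we obtain
\[
|w_r|=|\omega(w_r)|\le N/\eps+C\eps(|w_r|+N).
\]
Hence $\eps|w_r|\le2N$ for small $\eps$. By Lemma \ref{lem:move}(1),
\[
(g_r-\tfrac32T_r)(v,v)\ge\tfrac14N^2\ge\tfrac1{16}\eps^2T_r(v,v).
\]
That is, $(1+\eps^2/24)T_r\le\frac23g_r$, which proves the first assertion.

By Lemma \ref{lem:move}(2), (3) and \eqref{eq:sumq}, for small $\eps$,
\begin{align*}
D_r-D_0&\ge\sum_a\big(\eps^2q_a^{(a-1)}+\lambda E_a\big)-C\eps^4\\
&\ge\eps^2\sum_aq_a^{(r)}+(\lambda-C\eps^2)\sum_aE_a-C\eps^3
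\ \ge\ \eps^2\,\frac{\Lambda-1}\theta\,|T_r|_{g_r}^2-C\eps^3 .
\end{align*}
It remains to account for the change of $\theta$. If $p\ge0$, $s>0$ and $sp\le\frac23$, then
\[
\frac d{ds}\,\frac{-\log(1-sp)}s=\sum_{j\ge2}\frac{j-1}js^{j-2}p^j\le3p^2 .
\]
Apply this to the eigenvalues $p$ of $T_r$, with $1\le s\le1+\gamma\eps^2$. Replacing $\theta$ by $(1+\gamma\eps^2)\theta$ increases $\lambda\Psi$ by at most $3\Lambda\gamma\eps^2|T_r|_{g_r}^2/\theta$. Since $3\Lambda\gamma\le\Lambda-1$, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:interior}]
Start from $(g,F,\theta_0)$ and repeat Lemma \ref{lem:cycle} until $\theta\ge\theta_1$. This takes at most $C\eps^{-2}$ cycles, so $D$ drops by at most $C\eps$ at each point. Choose $\eps$ so that this is less than $\delta/2$. The final state $(g',F',\theta)$ satisfies $\|dF'\|_{g'}^2\le1/\theta_1\le\delta^2$ and $\Sc_{g',\mu}\ge D$. The curvature bound now follows from \eqref{eq:initial}.
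\end{proof}

\section{Scalar-mean extremality}\label{sec:extremal}

We return to the setting of the introduction, and treat both theorems through one function $Q_g(F)$ on $M$. At a point of $M$, let $v_1,\dots,v_k$ be an orthonormal eigenbasis of $dF\,dF^*$, with eigenvalues $p_i$. Let $\Omega$ be the curvature form of the horizontal distribution of the principal bundle $G\to X=G/H$, and put $\Omega_{ij}=\Omega(v_i,v_j)$. We consider two cases.
\begin{itemize}
\item \textbf{Case I:} $X$ is Einstein, and $Q_g(F)=\tr_gF^*\Ric_X$.
\item \textbf{Case II:} $X$ is arbitrary, and
\begin{equation}\label{eq:Q}
Q_g(F)=\tr_gF^*\Ric_X+\tfrac14\sum_{i,j}|\Omega_{ij}|^2(1-p_i)(1-p_j).
\end{equation}
\end{itemize}
The last sum equals $\sum_{i,j}\langle\Omega(Sv_i,Sv_j),\Omega_{ij}\rangle$ with $S=\mathrm{id}-dF\,dF^*$. So it is a quadratic form in $S$ with smooth coefficients.

The fibres of $G\to X$ are totally geodesic. Identifying $v_i$ with a horizontal lift, O'Neill's formulas \cite[Chapter 9]{Besse} read
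\begin{equation}\label{eq:oneill}
\begin{gathered}
\Sc_G=\Sc_X+\Sc_H-\tfrac14\sum_{i,j}|\Omega_{ij}|^2,\\
\Ric_G(v_i,v_i)=\Ric_X(v_i,v_i)-\tfrac12\sum_j|\Omega_{ij}|^2 .
\end{gathered}
\end{equation}
Since $\Ric_G\ge0$, in Case II we obtain
\begin{equation}\label{eq:Qshort}
\Sc_X-Q_g(F)\ge\tfrac12\sum_i(1-p_i)\Ric_X(v_i,v_i)\qquad\text{whenever }\|dF\|\le1 .
\end{equation}

\begin{proposition}\label{prop:extremal}
Suppose that $F,\tau,\eta$ are smooth; here $M$ may be disconnected. If, in either case, a smooth positive measure $\mu$ and a vector $\xi\in\R^m$ satisfy
\[
\Sc_{g,\mu}+|\xi|^2>Q_g(F)\ \text{ on }M,\qquad H_{g,\mu}+\langle\xi,\eta\rangle>\|d\eta\|_\tr\ \text{ on }\partial M,
\]
then $\deg(F,\tau,\eta)=0$.
\end{proposition}

\begin{proof}
Assume that the degree is nonzero.

\textbf{Case I.} Rescale $g_X$ so that $\Ric_X=g_X$, which does not change $Q_g(F)$. Let $3\sigma>0$ be the minimum of $\Sc_{g,\mu}+|\xi|^2-Q_g(F)$. Give
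\[
O=X\times\T^l\times(-1,1)^m
\]
a product metric, and fix an embedding of $\T^{n-1}\times[-2,2]$ into a coordinate ball of $O$. Let $0<\delta<\sigma$.

Apply Proposition \ref{prop:boundary} with $L=1/\delta$ to get $g_1\ge g$, $\mu_1$ and $f$. Extend $g_1,\mu_1,F$ smoothly to the double of $M$, and apply Proposition \ref{prop:interior} to get $g_2\ge g_1$ and $F'$. If $m=0$ we omit the first step and the doubling, and if $X$ is a point we omit the second step. Since $Q_{g_1}(F)\le Q_g(F)$, on the set $U=\{|f|_\infty<L\}\subset M$ we have
\[
\Sc_{g_2,\mu_1}\ge\sigma,\qquad\|dF'\|_{g_2}\le\delta,\qquad\|df\|_{g_2}\le1 .
\]
Pull back by $\tau$ the covering $z\mapsto jz$ of $\T^l$, and replace $M$ and $\tau$ by the resulting finite cover and lifted map. This keeps the degree, and for large $j$ it gives $\|d\tau\|_{g_2}\le\delta$. By Proposition \ref{prop:boundary}(1), the map
\[
\Phi=(F',\tau,\delta f)\colon U\to O
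\]
is proper and has degree $\deg(F,\tau,\eta)\neq 0$. Moreover $\|d\Phi\|_{g_2}\le2\delta$.

For generic $t_-\in(-2,-1)$ and $t_+\in(1,2)$, the set $N=\Phi^{-1}(\T^{n-1}\times[t_-,t_+])$ is a compact overtorical band. Its $g_2$-width is at least $c/\delta$, where $c>0$ depends only on the fixed embedding. Write $\mu_1=e^{-\phi}dv_{g_2}$. The metric $g_2+e^{-2\phi/d}g_{\T^d}$ on the overtorical band $N\times\T^d$ has the same width, and its scalar curvature is
\[
\Sc_{g_2,\mu_1}-\tfrac1d|\nabla\phi|^2 .
\]
For large $d$ this is at least $\sigma/2$. Theorem \ref{thm:band} then gives $c/\delta\le2\pi\sqrt{2/\sigma}$, which is false for small $\delta$.

\textbf{Case II.} After passing to a finite cover of $G$, we may assume that $G$ is a Riemannian product $G_0\times\T^j$ with $G_0$ semisimple. The tensor $\Ric_G$ is pulled back from $G_0$. There it is $-\frac14$ times the Killing form, a bi-invariant metric equal to its own Ricci tensor.

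Let $\widetilde M=F^*G$ be the pulled-back principal $H$-bundle, with its natural map $\widetilde F\colon\widetilde M\to G$. Give it the metric $\tilde g$ determined by $g$, the pulled-back connection and the metric of $H$. Pull back $\phi$, $\tau$ and $\eta$, and put $\tilde\mu=e^{-\phi}dv_{\tilde g}$. The fibres are totally geodesic, so the boundary inequality is unchanged, and
\begin{align*}
\Sc_{\tilde g,\tilde\mu}&=\Sc_{g,\mu}+\Sc_H-\tfrac14\sum_{i,j}|\Omega_{ij}|^2p_ip_j,\\
\tr_{\tilde g}\widetilde F^*\Ric_G&=\Sc_G+\sum_i(p_i-1)\Ric_G(v_i,v_i).
\end{align*}
Substituting \eqref{eq:oneill}, we get
\[
\Sc_{\tilde g,\tilde\mu}-\tr_{\tilde g}\widetilde F^*\Ric_G=\Sc_{g,\mu}-Q_g(F).
\]
The orientations of $G$ and $X$ orient the fibres, and hence $\widetilde M$. Since $\widetilde F$ is a diffeomorphism on fibres, $(\widetilde F,\tau,\eta)$ has the same degree as $(F,\tau,\eta)$, up to sign. This contradicts Case I for the Einstein manifold $(G_0,\Ric_{G_0})$ and the torus $\T^{j+l}$.
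\end{proof}

For Lipschitz maps we need an integral form of this result. Define, for $u\in W^{1,2}(M)$,
\[
\cI_{g,F,\xi}(u)=\int_M\Big(4|\nabla u|^2+\big(\Sc_g+|\xi|^2-Q_g(F)\big)u^2\Big)+2\int_{\partial M}\big(H_{\partial M}+\langle\xi,\eta\rangle-\|d\eta\|_\tr\big)u^2 .
\]
We call a quadratic form \emph{coercive} if it is at least $c\|u\|_{W^{1,2}}^2$ for some $c>0$.

\begin{lemma}\label{lem:spectral}
If $F$ and $\eta$ are Lipschitz and $\deg(F,\tau,\eta)\ne0$, then $\cI_{g,F,\xi}$ is not coercive, for any smooth metric $g$ and any $\xi\in\R^m$.
\end{lemma}

\begin{proof}
Suppose that it is coercive. Mollify $F$ and $\eta$ in Euclidean embeddings of the targets and project back. This gives smooth maps in the same homotopy classes that converge uniformly, and whose differentials are uniformly bounded and converge almost everywhere. The potentials in $\cI$ then converge in $L^p$ for every finite $p$. By the Sobolev and trace embeddings, coercivity persists. So we may assume that $F,\tau,\eta$ are smooth. Coercivity also persists if we replace $\|d\eta\|_\tr$ by a slightly larger smooth function $b>\|d\eta\|_\tr$.

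The first eigenfunction $u$ of the resulting form is smooth and positive, its eigenvalue $\lambda_1$ is positive, and
\[
-4\Delta u+\big(\Sc_g+|\xi|^2-Q_g(F)\big)u=\lambda_1u,\qquad2\partial_\nu u+\big(H_{\partial M}+\langle\xi,\eta\rangle-b\big)u=0 .
\]
For $\mu=u^2dv_g$ we have $\Sc_{g,\mu}=\Sc_g-4\Delta u/u$ and $H_{g,\mu}=H_{\partial M}+2\partial_\nu u/u$. This contradicts Proposition \ref{prop:extremal}.
\end{proof}

\section{The proof of the main theorems}\label{sec:proof}

We prove Theorems \ref{thm:main} and \ref{thm:listing} together, using Case II for the first and Case I for the second. Statements about $\partial M$ are void when $m=0$.

\subsection{The equality case}

\textbf{Claim A:} \emph{$\Sc_g=Q_g(F)$ and $H_{\partial M}=\|d\eta\|_\tr$. In Theorem \ref{thm:main}, moreover, $dF\,dF^*=\mathrm{id}$.}

\smallskip
By the hypotheses and \eqref{eq:Qshort}, both potentials of $\cI_{g,F,0}$ are nonnegative. If one of them were positive on a set of positive measure, the form would be coercive, since $M$ is connected. This is excluded by Lemma \ref{lem:spectral}. In Theorem \ref{thm:main} we then have $Q_g(F)=\Sc_g\ge\Sc_X$, and \eqref{eq:Qshort} forces $p_i=1$ for all $i$.

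\medskip
\textbf{Claim B:} \emph{$F$ is a smooth harmonic map from the interior of $M$ to $(X,\Ric_X)$, and}
\begin{equation}\label{eq:B}
\Ric_g=F^*\Ric_X,\qquad A=(d\eta^*d\eta)^{1/2},\qquad\int_{\partial M}\eta=0 .
\end{equation}

Let $A_\eta=(d\eta^*d\eta)^{1/2}$, computed with $g$ and viewed also as a bilinear form on $\partial M$. Write $d\eta=UA_\eta$ with $\|U\|\le1$. The factorization $d\eta=(UA_\eta^{1/2})A_\eta^{1/2}$ and the Cauchy--Schwarz inequality show that, for any metric $g'$,
\begin{equation}\label{eq:majorant}
\|d\eta\|_{\tr,g'}\le\tfrac12\big(\tr_gA_\eta+\tr_{g'}A_\eta\big),
\end{equation}
with equality for $g'=g$.

Let $g_t=g+t\dot g$, where $\dot g$ is a smooth symmetric tensor. Let $F_t=\exp_F(tV)$, where $V$ is a Lipschitz vector field along $F$ supported in the interior. Let $\xi\in\R^m$. Denote by $\cI_t$ the form $\cI_{g_t,F_t,t\xi}$ with the trace norm replaced by the right side of \eqref{eq:majorant}. This only lowers the form, so $\cI_t$ is not coercive.

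As bounded forms on $W^{1,2}(M)$, we have $\cI_t=\cI_0+t\dot\cI+O(t^2)$, and $\cI_0(u)=4\int|\nabla u|^2$ by Claim A. We assert that $\dot\cI(1)=0$. Otherwise choose the sign of $t$ so that $t\dot\cI(1)>0$, and write $u=a+u_0$, with $a$ constant and $\int u_0=0$. For small $t$, the Poincar\'e inequality gives
\[
\cI_t(u)\ge c\|u_0\|_{W^{1,2}}^2+c|t|a^2-C|t|\,|a|\,\|u_0\|_{W^{1,2}},
\]
with $c,C>0$ independent of $t$. So $\cI_t$ is coercive for small $t\neq0$ of that sign, a contradiction.

Recall the first variation formula
\[
\int_M\dot{\Sc}+2\int_{\partial M}\dot H=-\int_M\langle\Ric_g,\dot g\rangle-\int_{\partial M}\langle A,\dot g\rangle .
\]
The potentials vanish at $t=0$, so the variations of the volume elements do not contribute to $\dot\cI(1)$. In Case II, the last term of \eqref{eq:Q} is $O(t^2)$ by Claim A. Therefore, in both cases,
\begin{align*}
0=\dot\cI(1)={}&-\int_M\langle\Ric_g-F^*\Ric_X,\dot g\rangle-\int_{\partial M}\langle A-A_\eta,\dot g\rangle\\
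&+2\int_{\partial M}\langle\xi,\eta\rangle-\frac d{dt}\Big|_{t=0}\int_M\tr_gF_t^*\Ric_X\,dv_g .
\end{align*}
Since $\dot g,\xi,V$ are arbitrary, \eqref{eq:B} holds and $F$ is weakly harmonic into $(X,\Ric_X)$. A Lipschitz weakly harmonic map has bounded Laplacian in local coordinates, so it is smooth by elliptic regularity. This proves Claim B. In particular $\Ric_g\ge0$ and $A\ge0$.

\subsection{Splitting off the convex body}

\textbf{Claim C:} \emph{conclusions (1) and (2) of Theorem \ref{thm:main} hold.}

\smallskip
We may assume that $m\ge1$. As $\int_{\partial M}\eta=0$, there is $f\in W^{2,2}(M,\R^m)$ with
\[
\Delta f=0,\qquad\partial_\nu f=\eta .
\]
Let $d^\partial$ and $\nabla^\partial$ denote derivatives along $\partial M$. Reilly's formula \cite{Reilly}, after an integration by parts on $\partial M$, gives
\[
\sum_a\int_M\big(|\nabla^2f_a|^2+\Ric_g(\nabla f_a,\nabla f_a)\big)
=-\int_{\partial M}\Big(H_{\partial M}-2\langle d\eta,d^\partial f\rangle+\sum_aA(\nabla^\partial f_a,\nabla^\partial f_a)\Big).
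\]
The formula is valid for Lipschitz $\eta$, as one sees by approximating $\eta$ in $W^{1,2}(\partial M,\R^m)$ by smooth data of mean zero. Since $d\eta=UA$,
\[
2\langle d\eta,d^\partial f\rangle=2\langle UA^{1/2},(d^\partial f)A^{1/2}\rangle\le H_{\partial M}+\sum_aA(\nabla^\partial f_a,\nabla^\partial f_a).
\]
Hence each $\nabla f_a$ is parallel, and so smooth up to the boundary, and $\Ric_g(\nabla f_a,\nabla f_a)=0$. By \eqref{eq:B} and $\Ric_X>0$, we also get
\begin{equation}\label{eq:vertical}
dF(\nabla f_a)=0 .
\end{equation}

The matrix $\Gamma=(\langle\nabla f_a,\nabla f_b\rangle)$ is constant. The degree assumption forces $\eta=df(\nu)$ to be onto $\sph^{m-1}$, so $\Gamma$ is positive definite. Let $e$ be a unit eigenvector of $\Gamma$, with eigenvalue $\rho$. The function $\langle f,e\rangle$ has no critical point. It therefore attains its maximum on $\partial M$, where its gradient is $\sqrt\rho\,\nu$. At that point $\eta=\Gamma e/\sqrt\rho=\sqrt\rho\,e$, so $\rho=1$. Thus the fields $\nabla f_a$ are orthonormal. Since $|df(\nu)|=1$, the normal $\nu$ lies in their span. In other words, the parallel distribution $\ker df$ is tangent to $\partial M$.

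It follows that each component of a fibre of $f$ is a closed manifold, contained either in $\partial M$ or in the interior. Lifting paths orthogonally to the fibres identifies a neighborhood of the component isometrically with its product with a subset of $\R^m$. This subset can be taken convex, because $A\ge0$. So the space $\widetilde K$ of these components is a compact connected flat manifold with locally convex boundary, and $f$ induces a local isometry $\widetilde K\to\R^m$. A shortest path in $\widetilde K$ is mapped to a straight segment of the same length. Hence $\widetilde K$ is mapped isometrically onto a convex domain $K$ with smooth boundary.

The bundle $f\colon M\to K$ is locally a Riemannian product, and $K$ is simply connected. Therefore $M=Y\times K$, and $\eta=df(\nu)$ is the Gauss map of $K$. By \eqref{eq:vertical}, $F$ factors through $Y$. This proves Claim C.

\subsection{The closed factor}

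\begin{proof}[End of the proof of Theorems \ref{thm:main} and \ref{thm:listing}]
Since $K$ is contractible, $(F,\tau,\bar\eta)$ is homotopic, as a map of pairs, to a product map. Hence $(F,\tau)|_Y\colon Y\to X\times\T^l$ has nonzero degree. By Claim B, $F$ is smooth and harmonic on $Y$, and $\Ric_Y=F^*\Ric_X\ge0$.

Let $\tau'\colon Y\to\T^l$ be a harmonic map homotopic to $\tau|_Y$. By Bochner's theorem, the forms $d\tau'_j$ are parallel and $\Ric_Y(\nabla\tau'_j,\nabla\tau_j')=0$. Thus $dF(\nabla\tau'_j)=0$. The forms $d\tau_j'$ are linearly independent, because the degree is nonzero.

In Theorem \ref{thm:main}, $F$ is a Riemannian submersion by Claim A. Its kernel has rank $l$, so it is spanned by the fields $\nabla\tau'_j$. Their Gram matrix is constant, and its inverse is a flat metric on $\T^l$ for which $(F,\tau')$ is a local isometry. As $Y$ is closed, this map is a Riemannian covering.

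In Theorem \ref{thm:listing}, normalize $\Ric_X=g_X$. The Bochner formula for harmonic maps and $\Ric_Y=F^*g_X$ give
\[
0=\int_Y\Big(|\nabla dF|^2+|F^*g_X|^2-\sum_{i,j}\big\langle R_X(F_*e_i,F_*e_j)F_*e_j,F_*e_i\big\rangle\Big).
\]
By \eqref{eq:DK}, $\nabla dF=0$. So $(F,\tau')$ is totally geodesic and has constant rank. The rank is maximal since the degree is nonzero, and the map is a covering.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:convex} and \ref{cor:closed}]
Corollary \ref{cor:closed} is a special case of Theorem \ref{thm:main}. For Corollary \ref{cor:convex}, let $\nu_0$ be the Gauss map of $K_0$, let $A_0=d\nu_0\ge0$, and put $\eta=\nu_0\circ P$. Then $\deg(F,\tau,\eta)\ne0$ and
\[
\|d\eta\|_\tr\le(\tr A_0)\circ P\le H_{\partial M}.
\]
So Theorem \ref{thm:main} applies, and both inequalities are equalities. Suppose now that $A_0>0$. Then $P=\nu_0^{-1}\circ\eta$ is smooth and factors through $\partial K$. The tangent planes of $\partial K$ at $z$ and of $\partial K_0$ at $P(z)$ are parallel. Identifying them, we have $A_{\partial K}=A_0\,dP$, and so $\tr(A_0\,dP)=\tr A_0$. Since $A_0>0$ and $\|dP\|\le1$, this forces $dP=\mathrm{id}$. As $\partial K$ is connected, $P$ is a translation.
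\end{proof}

\appendix

\section{The weighted scalar curvature of a graph}\label{app:graph}

\begin{proof}[Proof of Lemma \ref{lem:graph}]
Give $M\times\R$ the metric $\hat g=g+(dt+\alpha)^2$ and the measure $\hat\mu=e^{-\phi}dv_{\hat g}=\mu\otimes dt$. The projection to $(M,g)$ is a Riemannian submersion with geodesic fibres and curvature form $d\alpha$. By O'Neill's formula,
\[
\Sc_{\hat g,\hat\mu}=\Sc_{g,\mu}-\tfrac14|d\alpha|_g^2 .
\]
The slices $M\times\{t\}$ carry the metric $g'=g+\alpha^2$ and the measure $e^{-\phi}dv_{g'}=W\mu$. We have $|dt|_{\hat g}=W$, and the unit normal $\mathbf n=\hat\nabla t/W$ is independent of $t$ and projects to $-Z$. So the weighted mean curvature of the slices is $\Div_{\hat\mu}\mathbf n=-\cH$, and its derivative along $\mathbf n$ is $Z(\cH)$.

Let $\mathrm{II}$ be the second fundamental form of the slices, and put $\mathcal R=(\Ric_{\hat g}+\hat\nabla^2\phi)(\mathbf n,\mathbf n)$. The Gauss equation, together with the formula for the Laplacian of $\phi$ on a hypersurface, gives
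\begin{equation}\label{eq:gauss}
\Sc_{g',W\mu}=\Sc_{\hat g,\hat\mu}-2\mathcal R-|\mathrm{II}|^2+\cH^2 .
\end{equation}
Let $u=1/W$, and let $\Delta'$ be the weighted Laplacian of $(g',W\mu)$. The flow of $u\mathbf n$ takes slices to slices. The variation formula for the weighted mean curvature therefore gives
\begin{equation}\label{eq:jacobi}
Z(\cH)=-\frac{\Delta'u}u-|\mathrm{II}|^2-\mathcal R .
\end{equation}
Finally, apply \eqref{eq:weight} with $v=-\log u$, and then use \eqref{eq:gauss} and \eqref{eq:jacobi}:
\begin{align*}
\Sc_{g',\mu}&=\Sc_{g',W\mu}-\frac{2\Delta'u}u+|d\log u|_{g'}^2\\
&=\Sc_{\hat g,\hat\mu}+\cH^2+2Z(\cH)+|\mathrm{II}|^2+|d\log u|_{g'}^2 . \qedhere
\end{align*}
\end{proof}

\section{Maximum principles for the graph equation}\label{app:mp}

\begin{proof}[Proof of Lemma \ref{lem:exist}]
We use the continuity method, as for the regularized Jang equation in \cite{SY81}. Let $-h_0$ be the value of $\cH$ for $f=0$, and let $h_s=(1-s)h_0+sh$ for $s\in[0,1]$. The equation $\cH=\chi(f)-h_s$ is quasilinear elliptic, and $f=0$ solves it for $s=0$. Its linearization has the form $w\mapsto\Div_\mu(\mathsf a\nabla w)-\chi'(f)w$ with $\mathsf a$ positive definite, so it is invertible. It remains to prove a priori estimates.

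At a maximum of $f$ we have $df=0$ and $\nabla^2f\le0$, so $\cH\le-h_0$. The opposite inequality holds at a minimum. Thus $|\chi(f)|\le\sup|h-h_0|$. So $f$ stays in a fixed compact subset of $I$, on which $\chi'\ge c>0$.

The shift $t\mapsto t+f$ identifies the metric $\hat g$ of Appendix \ref{app:graph} with $g+(dt+B)^2$. Hence $|\mathcal R|\le C$ independently of $f$. At a maximum of $W$, the function $u$ has a minimum, and \eqref{eq:jacobi} gives
\[
C\ge Z(\cH)=\chi'(f)Z(f)-Z(h_s).
\]
Since $Z(f)\ge W-1-|B|$ and $|Z|\le1$, this bounds $W$. The equation is now uniformly elliptic. The H\"older gradient estimate and the Schauder estimates \cite[Chapters 13 and 6]{GT} bound all higher derivatives.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:barrier}]
This is the comparison with hemispheres of Concus--Finn \cite{CF}. By symmetry it suffices to treat the upper sign. We may assume that $\rho$ is less than the injectivity radius. Let $d=\operatorname{dist}(p,\cdot)$ and $w=\sqrt{\rho^2-d^2}$. The vector field associated with $dw$ by \eqref{eq:WZ} is $-\nabla(d^2)/(2\rho)$, and its $\mu$-divergence on $B_\rho(p)$ is at least $-C(g,\mu,\rho)$.

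Since $w$ has infinite slope at $\partial B_\rho(p)$, the minimum of $f-w$ over the closed ball is attained at an interior point $x$. There $df=dw$ and $\nabla^2f\ge\nabla^2w$, so $\kappa f(x)-h(x)\ge-C$. Finally,
\[
f(p)\ge f(x)+w(p)-w(x)\ge f(x)\ge(R-C)/\kappa. \qedhere
\]
\end{proof}

\section{The band width inequality}\label{app:band}

An \emph{overtorical band} is a compact oriented manifold $N^d$, $d\ge2$, with $\partial N=\partial_-N\sqcup\partial_+N$, that admits a map of nonzero degree to $\T^{d-1}\times[-1,1]$ taking $\partial_\pm N$ to $\T^{d-1}\times\{\pm1\}$. Its \emph{width} is the distance from $\partial_-N$ to $\partial_+N$.

\begin{theorem}[{Gromov \cite[Section 2]{GromovMetric}}]\label{thm:band}
If an overtorical band $N^d$ has scalar curvature at least $\sigma>0$, then its width is at most $2\pi\sqrt{\frac{d-1}{d\sigma}}$. In particular, the width is less than $2\pi/\sqrt\sigma$.
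\end{theorem}

For $d>8$, the argument in \cite{GromovMetric} relies on the minimal slicings of Schoen--Yau \cite{SY22}. The theorem also follows, on unwinding the torus directions, from the cube inequality, which is proved in all dimensions in \cite{BiZhu} and \cite{Bi}. Any bound $C/\sqrt\sigma$ with $C$ independent of $d$ would be enough for this paper.

\begin{thebibliography}{99}

\bibitem{Besse} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Bi} Y. Bi, \emph{A note on the cube inequality}, arXiv:2610.28390.

\bibitem{BiZhu} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{Chow} T.-K. A. Chow, \emph{Sharp fill-in inequalities and rigidity for spin initial data sets}, arXiv:2611.19617.

\bibitem{CF} P. Concus and R. Finn, \emph{On capillary free surfaces in a gravitational field}, Acta Math. \textbf{132} (1974), 207--223.

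\bibitem{DK} D. DeTurck and N. Koiso, \emph{Uniqueness and non-existence of metrics with prescribed Ricci curvature}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{1} (1984), 351--359.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Goette} S. Goette, \emph{Scalar curvature estimates by parallel alternating torsion}, Trans. Amer. Math. Soc. \textbf{363} (2011), 165--183.

\bibitem{GS} S. Goette and U. Semmelmann, \emph{Scalar curvature estimates for compact symmetric spaces}, Differential Geom. Appl. \textbf{16} (2002), 65--78.

\bibitem{GromovMetric} M. Gromov, \emph{Metric inequalities with scalar curvature}, Geom. Funct. Anal. \textbf{28} (2018), 645--726.

\bibitem{GromovDozen} M. Gromov, \emph{A dozen problems, questions and conjectures about positive scalar curvature}, arXiv:1710.05946.

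\bibitem{GromovBoundary} M. Gromov, \emph{Scalar curvature of manifolds with boundaries: natural questions and artificial constructions}, arXiv:1811.04311.

\bibitem{GromovFour} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

\bibitem{JW} X. Jiang and Z. Wang, \emph{Hyperbolic comparison and rigidity for the hyperspherical radius}, arXiv:2610.28450.

\bibitem{KY} D. Ko and X. Yao, \emph{Capillary minimal slicing and scalar curvature rigidity}, arXiv:2602.21071.

\bibitem{Listing} M. Listing, \emph{Scalar curvature on compact symmetric spaces}, arXiv:1007.1832.

\bibitem{Llarull} M. Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. \textbf{310} (1998), 55--71.

\bibitem{Lott} J. Lott, \emph{Index theory for scalar curvature on manifolds with boundary}, Proc. Amer. Math. Soc. \textbf{149} (2021), 4451--4459.

\bibitem{Lu} C. Lu, \emph{Scalar--mean rigidity for hyperbolic balls in dimensions $2\le n\le5$}, arXiv:2610.29488.

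\bibitem{MinOo} M. Min-Oo, \emph{Scalar curvature rigidity of certain symmetric spaces}, Geometry, topology, and dynamics (Montreal, 1995), CRM Proc. Lecture Notes \textbf{15}, Amer. Math. Soc., 1998.

\bibitem{Muller} R. M\"uller, \emph{Ricci flow coupled with harmonic map flow}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{45} (2012), 101--142.

\bibitem{OAI} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Reilly} R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977), 459--472.

\bibitem{SY81} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. \textbf{79} (1981), 231--260.

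\bibitem{SY22} R. Schoen and S.-T. Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, Surv. Differ. Geom. \textbf{24}, International Press, 2022, 441--480.

\bibitem{SunDai} Y. Sun and X. Dai, \emph{Gromov rigidity of bi-invariant metrics on Lie groups and homogeneous spaces}, SIGMA \textbf{16} (2020), 068.

\bibitem{WWXZ} G. Wang, J. Wang, Z. Xie and B. Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.

\bibitem{WWZ} J. Wang, Z. Wang and B. Zhu, \emph{Scalar-mean rigidity theorem for compact manifolds with boundary}, arXiv:2409.14503.

\end{thebibliography}

\end{document}
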